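\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\theoremstyle{plain}
\newtheorem*{que}{Question}
\newtheorem*{thmintr}{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{cor}[dfn]{Corollary}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\art}{art}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Qcm}{\Q^{\rm cm}}
\newcommand{\Cat}{\mathcal C}
\newcommand{\Mot}{\mathcal N}

\begin{document}
\title{Homotopy Types of Simply Connected Conjugate Varieties}
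\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which automorphisms of $\C$ can change the homotopy type of a simply connected smooth projective variety whose motive is of abelian type. They are those which differ from both the identity and complex conjugation on the field of moduli of all CM abelian varieties and their torsion points. In particular the absolute Galois group is far from acting faithfully on these homotopy types. For arbitrary motives we obtain the same answer conditionally, assuming the Hodge conjecture and a positive answer to a question of Serre.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a smooth complex projective variety and let $X^\sigma$ be its conjugate by $\sigma\in\Aut(\C)$. The two varieties have the same profinite homotopy type (\cite{AM}), but Serre showed in \cite{Se64} that their fundamental groups can differ. Abelson \cite{Ab} found conjugate varieties with finite fundamental group which are not homotopy equivalent. Charles \cite{Ch} found examples with different real cohomology algebras, and Schreieder \cite{Sch} found simply connected ones.

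One can ask \emph{which} automorphisms $\sigma$ change the topology of some variety. If fundamental groups are allowed, then essentially all elements of $\Gal(\bar\Q/\Q)$ do. Bauer, Catanese and Grunewald \cite{BCG} prove that every nontrivial element which is not conjugate to complex conjugation changes the fundamental group of a surface isogenous to a product of curves; see also \cite{GJ}. Their method says nothing about simply connected varieties, and so leaves the following problem.

\begin{que}
Which elements of $\Gal(\bar\Q/\Q)$ change the homotopy type of a simply connected smooth projective variety? Do all of them, apart from the identity and complex conjugation?
\end{que}

We answer this for varieties \emph{of abelian type}, that is, for varieties whose motive lies in the tensor category generated by abelian varieties (Definition \ref{AbType}). Let $M\subset\bar\Q$ be the field generated by the fields of moduli of all polarized abelian varieties with complex multiplication together with their torsion points. It is an abelian extension of the union $\Qcm$ of all CM fields.

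\begin{thmintr}
For $\sigma\in\Aut(\C)$ the following are equivalent.
\begin{enumerate}
\item[(a)] The restriction of $\sigma$ to $M$ is the identity or complex conjugation.
\item[(b)] If $X$ is of abelian type and $X$ and $X^\sigma$ are simply connected, then $X$ and $X^\sigma$ are homotopy equivalent.
\item[(c)] If $X$ is the blow-up of a product of projective spaces along an abelian variety with complex multiplication, then the graded rings $H^*(X,\Z)$ and $H^*(X^\sigma,\Z)$ are isomorphic.
\end{enumerate}
\end{thmintr}

The surfaces of \cite{BCG} are of abelian type, so the difference between this theorem and theirs comes entirely from the fundamental group. As a concrete consequence, let $X$ be of abelian type over a number field of degree $n\geq5$ which has Galois group $S_n$ and is not totally real. Then all simply connected conjugates of $X$ are homotopy equivalent (Corollary \ref{SnFields}).

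We do not settle the question unconditionally for all varieties. One half of the answer is unconditional: by the theorem, every $\sigma$ which fails (a) changes the homotopy type of a rational variety. For the other half, beyond abelian type, we need the Hodge conjecture and a positive answer to Serre's question whether the derived motivic Galois group of $\bar\Q$ is simply connected. Under these two assumptions the answer is again (a), by Corollary \ref{Conditional}.

The proof has two parts. An automorphism which fixes $M$ fixes the special points of every Shimura variety of Hodge type, and hence each connected component. We deduce that the isomorphism which it induces on ad\`elic cohomology is a limit of isomorphisms of rational cohomology algebras. Formality and Sullivan's arithmetic square turn one of these into a homotopy equivalence. In the other direction we recover an abelian variety with complex multiplication, together with its finite subgroups, from the cohomology ring of a blow-up. The idea of recording endomorphisms in such rings is due to Voisin \cite{Vo}, and was applied to conjugate varieties in \cite{Ch} and \cite{Sch}. The ring determines the action of $\sigma$ on torsion points only up to a scalar, which we remove by class field theory.

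\bigskip
\noindent{\bf Notations and Conventions}

\medskip
\noindent{\bf General.} Varieties are smooth, projective and connected, and are defined over $\C$ unless stated otherwise. We take $\bar\Q\subset\C$ and write $\iota$ for complex conjugation. The ring of finite ad\`eles is $\A_f=\hat\Z\otimes\Q$, and $\A_{K,f}=K\otimes\A_f$ for a number field $K$.

\medskip
\noindent{\bf Conjugates.} The projection $X^\sigma\to X$ is an isomorphism of schemes. By the comparison with \'etale cohomology it induces an isomorphism of graded algebras
$$
\sigma_f\colon H^*(X,\A_f)\to H^*(X^\sigma,\A_f).
$$
Complex conjugation gives a diffeomorphism $X^\sigma\to X^{\iota\sigma}$, which changes the sign of first Chern classes.

\section{Abelian Varieties with Complex Multiplication}

\subsection{The Main Theorem of Complex Multiplication}
An abelian variety $B$ of dimension $g$ is called \emph{CM} if $\End(B)\otimes\Q$ contains a commutative semisimple algebra of dimension $2g$. We put $V_f(B)=H_1(B,\A_f)$. The action of $\sigma$ on torsion points gives an isomorphism $\sigma\colon V_f(B)\to V_f(B^\sigma)$.

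Let $K\subset\C$ be a CM field which is Galois over $\Q$. For a CM type $\Phi\subset\Gal(K/\Q)$ and $s\in\A_{K,f}^\times$ we put
$$
N_\Phi(s)=\prod_{\varphi\in\Phi}\varphi^{-1}(s).
$$
We use the theorem of Shimura and Taniyama in the following form. See Theorem 11.2 in \cite{Mi}, whose normalization of the Artin map we follow.

\begin{thm}\label{MainCM}
Let $B$ be of CM type $(K,\Phi)$, let $\sigma\in\Aut(\C/K)$ and let $s\in\A_{K,f}^\times$ satisfy $\art_K(s)=\sigma|_{K^{\rm ab}}$. There is a $K$-linear quasi-isogeny $\alpha\colon B\to B^\sigma$ such that $\alpha(N_\Phi(s)x)=\sigma(x)$ for all $x\in V_f(B)$.
\end{thm}

\begin{lem}\label{FixQcm}
Suppose that for every CM abelian variety $B$ there is an isomorphism $u\colon B\to B^\sigma$ with $u\circ a=a^\sigma\circ u$ for all $a\in\End(B)$. Then $\sigma$ fixes $\Qcm$.
\end{lem}
\begin{proof}
Let $K$ be a Galois CM field. If $B$ has type $(K,\Phi)$, then $B^\sigma$ has type $(K,\sigma\Phi)$. So $\sigma\Phi=\Phi$ for every $\Phi$. If $\sigma|_K\neq1$, then some CM type contains $1$ and not $\sigma|_K$, which is a contradiction.
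\end{proof}

\subsection{The Field $M$}
\begin{dfn}
Let $M$ be the compositum of the fields of moduli of all tuples $(B,\lambda,x_1,\dots,x_k)$, where $B$ is a CM abelian variety, $\lambda$ is a polarization and the $x_i$ are torsion points.
\end{dfn}

So $\sigma$ fixes $M$ exactly when each such tuple is isomorphic to its conjugate by $\sigma$.

\begin{lem}\label{FieldM}
An automorphism $\sigma$ fixes $M$ if and only if for every CM abelian variety $B$ there is an isomorphism $u\colon B\to B^\sigma$ which agrees with $\sigma$ on all torsion points. The field $M$ is an abelian extension of $\Qcm$.
\end{lem}
\begin{proof}
Suppose that $\sigma$ fixes $M$. For every $n$ there is an isomorphism $(B,\lambda)\to(B^\sigma,\lambda^\sigma)$ which agrees with $\sigma$ on $B[n!]$. There are only finitely many isomorphisms between two polarized abelian varieties, so one of them works for all $n$.

Conversely, let $u$ agree with $\sigma$ on torsion points. The Riemann form of $u^*\lambda^\sigma$ is that of $\lambda$ multiplied by the value $\chi(\sigma)\in\hat\Z^\times$ of the cyclotomic character. Thus $\chi(\sigma)$ is a positive rational number, so it is $1$ and $u$ respects the polarizations. This proves the equivalence.

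Torsion points are dense, so $u$ is compatible with all endomorphisms. Lemma \ref{FixQcm} gives $\Qcm\subset M$.

Finally, let $\sigma$ fix the maximal abelian extension of $\Qcm$. Take $s=1$ in Theorem \ref{MainCM}. It shows that $\sigma\colon V_f(B)\to V_f(B^\sigma)$ is induced by a quasi-isogeny whenever $B$ has CM by a Galois CM field. This property passes to products and to isogeny factors, hence to all CM abelian varieties. The quasi-isogeny preserves the integral Tate modules, so it is an isomorphism. Therefore $\sigma$ fixes $M$.
\end{proof}

\subsection{A Criterion in Terms of Finite Subgroups}
Cohomology rings will give us access to finite subgroups, but not to individual torsion points. We show here that this is enough.

\begin{dfn}\label{Compat}
Let $B$ be a CM abelian variety and $N\geq1$. We say that $\sigma$ is \emph{compatible with $(B,N)$} if there is an isomorphism $u\colon B\to B^\sigma$ such that
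\begin{enumerate}
\item[(i)] $u\circ a=a^\sigma\circ u$ for all $a\in\End(B)$,
\item[(ii)] $u^*L^\sigma=L$ for all $L\in\NS(B)$,
\item[(iii)] $u(H)=\sigma(H)$ for all subgroups $H\subset B[N]$.
\end{enumerate}
\end{dfn}

By (i), such an isomorphism respects direct factors. Hence compatibility with $(B\times B',NN')$ implies compatibility with $(B,N)$.

\begin{prp}\label{Criterion}
If $\sigma$ is compatible with all pairs $(B,N)$, then $\sigma$ fixes $M$.
\end{prp}
\begin{proof}
{\bf Step 1.} By Lemma \ref{FixQcm} the automorphism $\sigma$ fixes $\Qcm$. For a given $B\neq0$ only finitely many isomorphisms satisfy (ii), so a single $u$ satisfies (i)--(iii) for all $N$. Then $u^{-1}\circ\sigma$ is an automorphism of $B_{\rm tors}\cong(\Q/\Z)^{2g}$ which preserves every cyclic subgroup. So it is a scalar, and
\begin{equation}\label{Scalar}
\sigma=z\,u\quad\text{on }V_f(B),\qquad z\in\hat\Z^\times.
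\end{equation}
If also $\sigma=z'u'$, then the scalar $z/z'$ is induced by an automorphism of the lattice $H_1(B,\Z)$, and so equals $\pm1$. Applying this to the factors of a product $B\times B'$, we see that the class of $z$ in $\hat\Z^\times/\{\pm1\}$ does not depend on $B$. After replacing $u$ by $-u$ where necessary, one and the same $z$ satisfies \eqref{Scalar} for all $B$. By Lemma \ref{FieldM} it remains to prove that $z=\pm1$.

\medskip\noindent
{\bf Step 2.} Let $K=\Q(\zeta_N)$ with $N\geq3$, and let $K^+$ be its maximal real subfield. Choose $s\in\A_{K,f}^\times$ with $\art_K(s)=\sigma|_{K^{\rm ab}}$. Comparing Theorem \ref{MainCM} with \eqref{Scalar}, we find for every CM type $\Phi$ of $K$ an element $a_\Phi\in K^\times$ such that
$$
N_\Phi(s)=z\,a_\Phi .
$$
Take $\Phi$ containing $1$, and let $\Phi'$ be obtained from it by replacing $1$ by $\iota$. Then $s/\bar s=a_\Phi/a_{\Phi'}$ lies in $K^\times$ and has norm $1$ to $K^+$. By Hilbert's Theorem 90 it equals $k/\bar k$ for some $k\in K^\times$. The field $K$ is totally imaginary, so replacing $s$ by $s/k$ does not change $\art_K(s)$. We may therefore assume that $s\in\A_{K^+,f}^\times$.

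Now $z\,a_\Phi=N_\Phi(s)=\Nm_{K^+/\Q}(s)$. In particular $a_\Phi\in\Q^\times$. Since $K^+$ is totally real, the Artin map $\A_f^\times\to\Gal(K^+/\Q)$ is trivial on $\Q^\times$ as well as on norms from $K^+$. It is therefore trivial on $z$, which means that $z\equiv\pm1\pmod N$. This holds for every $N\geq3$, so $z=\pm1$.
\end{proof}

\section{Rational and Profinite Homotopy Types}

\subsection{The Arithmetic Square}
Let $Y$ and $X$ be simply connected finite CW complexes with the same rational homotopy type. The homotopy classes of automorphisms of the minimal model of $Y$ form a linear algebraic group $\mathcal G$ over $\Q$. The homotopy classes of isomorphisms between the two minimal models form a $\mathcal G$-torsor $\mathcal P$. Its rational points are the classes of equivalences $Y_\Q\to X_\Q$. We write $\hat Y$ and $\hat X$ for the profinite completions.

We use the following results of Sullivan and Wilkerson. See \S3 in \cite{Su74}, \S\S6 and 10 in \cite{Su77}, and \cite{Wi}.

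\begin{thm}\label{SW}
With these notations the following hold.
\begin{enumerate}
\item[(i)] The kernel of the action of $\mathcal G$ on $H^*(Y,\Q)$ is unipotent.
\item[(ii)] An equivalence $\alpha\colon\hat Y\to\hat X$ determines a point $[\alpha]\in\mathcal P(\A_f)$, compatibly with composition and with the induced maps on cohomology. The self-equivalences of $\hat Y$ give an open subgroup $U$ of $\mathcal G(\A_f)$.
\item[(iii)] If $[\alpha]\in\mathcal P(\Q)$, then there is a homotopy equivalence $Y\to X$ whose rationalization is $[\alpha]$.
\end{enumerate}
\end{thm}

\subsection{Formal Spaces}
For formal spaces the last condition can be arranged by looking at cohomology alone.

\begin{prp}\label{Formal}
Let $Y$ and $X$ be simply connected finite CW complexes which are formal over $\Q$, and let $\alpha\colon\hat Y\to\hat X$ be an equivalence. Suppose that $\alpha^*\colon H^*(X,\A_f)\to H^*(Y,\A_f)$ is the limit, in the ad\`elic topology on isomorphisms, of a sequence of graded algebra isomorphisms
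$$
\phi_n\colon H^*(X,\Q)\to H^*(Y,\Q).
$$
Then for all large $n$ the map $\phi_n$ is induced by a homotopy equivalence $Y\to X$.
\end{prp}
\begin{proof}
Let $\mathcal I$ be the affine $\Q$-scheme of graded algebra isomorphisms from $H^*(X,\Q)$ to $H^*(Y,\Q)$. By formality every such isomorphism, over any extension field of $\Q$, is induced by an isomorphism of minimal models. So $Y$ and $X$ have the same rational homotopy type and $\mathcal P\to\mathcal I$ is surjective.

By Theorem \ref{SW}(i) this map is a torsor under a unipotent group. The base is affine and the characteristic is zero, so the torsor is trivial. Thus $\mathcal P$ is the product of $\mathcal I$ with an affine space. Since $\Q$ is dense in $\A_f$, we can lift the $\phi_n$ to points $p_n\in\mathcal P(\Q)$ which converge to $[\alpha]$.

By Theorem \ref{SW}(ii) we have $p_n\in[\alpha]U$ for large $n$. Hence $p_n=[\alpha\circ\beta_n]$ for a self-equivalence $\beta_n$ of $\hat Y$, and Theorem \ref{SW}(iii) applies to $\alpha\circ\beta_n$.
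\end{proof}

\begin{dfn}
We say that $\sigma$ is \emph{approximable} on a variety $X$ if $\sigma_f$ is a limit of graded algebra isomorphisms $H^*(X,\Q)\to H^*(X^\sigma,\Q)$.
\end{dfn}

\begin{cor}\label{ApproxHE}
If $X$ and $X^\sigma$ are simply connected and $\sigma$ is approximable on $X$, then $X$ and $X^\sigma$ are homotopy equivalent.
\end{cor}
\begin{proof}
Both varieties are formal over $\Q$, by \cite{DGMS} and \S12 in \cite{Su77}. By the comparison theorem of \cite{AM}, the isomorphism of schemes $X^\sigma\to X$ gives an equivalence of profinite completions which induces $\sigma_f$. Apply Proposition \ref{Formal}.
\end{proof}

\section{Conjugates of Simply Connected Varieties}

\subsection{Varieties of Abelian Type}
We work with motives for absolute Hodge cycles over $\C$, as in \S6 of \cite{DM}. The motive of $X$ is denoted by $h(X)$. For a motive $\Mot$, let $\langle\Mot\rangle$ be the Tannakian category generated by $\Mot$ and $\Q(1)$.

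\begin{dfn}\label{AbType}
A variety $X$ is \emph{of abelian type} if $h(X)$ lies in $\langle h^1(A)\rangle$ for some abelian variety $A$.
\end{dfn}

Curves, abelian varieties, Fermat hypersurfaces, K3 surfaces and cubic fourfolds are of abelian type (\cite{DM}, \cite{An}). The class is closed under products, projective bundles, blow-ups with centre in the class, and images of surjective morphisms.

A category $\Cat=\langle\Mot\rangle$ has two fibre functors over $\Q$. The first is the Betti realization $\omega$. The second, $\omega^\sigma$, sends a motive to the Betti realization of its conjugate. Let $P$ be the scheme of tensor isomorphisms $\omega\to\omega^\sigma$. It is a torsor under $\Aut^\otimes(\omega)$, and the maps $\sigma_f$ define a point of $P(\A_f)$.

The grading and the cup product on $h(X)$ are given by morphisms of motives. This has the following consequence.

\begin{lem}\label{Torsor}
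If $h(X)$ lies in $\Cat$ and $\sigma_f$ lies in the closure of $P(\Q)$ in $P(\A_f)$, then $\sigma$ is approximable on $X$. \qed
\end{lem}

\subsection{Special Points and Approximation}
\begin{prp}\label{Approx}
If $\sigma$ fixes $M$, then it is approximable on every variety of abelian type.
\end{prp}
\begin{proof}
Let $A\neq0$ be an abelian variety. We verify the condition of Lemma \ref{Torsor} for $\Cat=\langle h^1(A)\rangle$.

\medskip\noindent
{\bf Step 1.} Put $V=H_1(A,\Q)$. Let $h$ be the homomorphism defining its Hodge structure and let $G\subset\GL(V)$ be its Mumford-Tate group. Hodge cycles on abelian varieties are absolute Hodge cycles (\cite{De}), so $\Aut^\otimes(\omega)=G$. The group $G$ is reductive and contains the scalars. It is therefore the stabilizer of a finite family $t$ of Hodge tensors in spaces $V^{\otimes m}\otimes(V^\vee)^{\otimes m}$. We identify $P$ with the scheme of linear isomorphisms $V\to H_1(A^\sigma,\Q)$ which send $t$ to its conjugate $t^\sigma$.

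Let $\Omega$ be the $G(\R)$-conjugacy class of $h$, let $\Omega^+$ be the component containing $h$, and let $\mathbb K\subset G(\A_f)$ be a neat compact open subgroup. We recall the modular description of
$$
Sh_{\mathbb K}(\C)=G(\Q)\backslash\Omega\times G(\A_f)/\mathbb K
$$
from \S\S7 and 14 in \cite{Mi}. Its points are the isogeny classes of triples $(B,t_B,\eta\mathbb K)$. Here $B$ is an abelian variety, $t_B$ is a family of Hodge tensors, and $\eta\colon V\otimes\A_f\to V_f(B)$ is an isomorphism sending $t$ to $t_B$. One requires that some isomorphism $a\colon H_1(B,\Q)\to V$ send $t_B$ to $t$ and the Hodge structure $h_B$ into $\Omega$. The corresponding point is $[ah_Ba^{-1},a\circ\eta]$.

Let $E$ be the reflex field. The action of $\Aut(\C/E)$ given by the canonical model is
$$
\sigma(B,t_B,\eta\mathbb K)=\bigl(B^\sigma,t_B^\sigma,(\sigma\circ\eta)\mathbb K\bigr).
$$
As it comes from a model over $E$, this action permutes the connected components.

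\medskip\noindent
{\bf Step 2.} We have $E\subset\Qcm\subset M$, so our automorphism $\sigma$ acts on $Sh_{\mathbb K}(\C)$. Let $S$ be the component which is the image of $\Omega^+\times\{1\}$. It contains a special point. This is a triple $(B,t_B,\eta\mathbb K)$ in which $B$ is CM.

By Lemma \ref{FieldM} there is an isomorphism $u\colon B\to B^\sigma$ which induces $\sigma$ on $V_f(B)$. It sends $t_B$ to $t_B^\sigma$, because this can be checked on \'etale realizations, and it sends $\eta$ to $\sigma\circ\eta$. So $\sigma$ fixes this special point. It follows that $\sigma(S)=S$.

\medskip\noindent
{\bf Step 3.} The triple $(A,t,\mathrm{id}\cdot\mathbb K)$ is the point $[h,1]$ of $S$. By Step 2 its conjugate is $[h',1]$ for some $h'\in\Omega^+$. Thus there is an isomorphism $a\colon H_1(A^\sigma,\Q)\to V$ which sends $t^\sigma$ to $t$ and satisfies $a\circ\sigma\in\mathbb K$. In other words, $a^{-1}$ is a point of $P(\Q)$ which lies in $\sigma_f\mathbb K$. Since $\mathbb K$ can be taken arbitrarily small, the proposition follows.
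\end{proof}

\subsection{Blowing Up Abelian Varieties}\label{BlowUp}
Let $A$ be an abelian variety of dimension $g\geq2$. Choose very ample classes $L_1,\dots,L_r$ which span $\NS(A)\otimes\Q$. Choose $m>r+2g+2$ such that each $L_i$ gives an embedding of $A$ into $\P^m\subset\P^{m+i}$. Together these embed $A$ in
$$
\Pi=\P^{m+1}\times\dots\times\P^{m+r},
$$
with codimension $c\geq g+2$. Let $X_A$ be the blow-up of $\Pi$ along $A$. It is of abelian type. All its conjugates are rational, and hence simply connected.

\begin{lem}\label{Recover}
Suppose that the graded rings $H^*(X_A,\Z)$ and $H^*(X_A^\sigma,\Z)$ are isomorphic. Then there are an isomorphism $\phi\colon H^1(A,\Z)\to H^1(A^\sigma,\Z)$ and a sign $\epsilon$ such that
$$
(\wedge^2\phi)(L)=\epsilon L^\sigma\qquad\text{for all }L\in\NS(A).
$$
\end{lem}
\begin{proof}
Let $\Psi$ be an isomorphism of the two rings. Write $j\colon D\to X_A$ for the exceptional divisor, $e$ for its class, and put $\xi=j^*e$. Let $h_1,\dots,h_r$ be the hyperplane classes of $\Pi$. We mark the corresponding objects for $X_A^\sigma$ with a prime.

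The classes $h_1,\dots,h_r,e$ form a basis of $H^2(X_A,\Z)$. By the blow-up formula, $j_*$ is injective on $\bigoplus_{k\leq c-2}H^*(A,\Z)\xi^k$ and identifies $H^1(A,\Z)$ with $H^3(X_A,\Z)$. We let $\phi$ be the map induced by $\Psi$ on $H^3$.

\medskip\noindent
{\bf Step 1.} Let $W$ be the $\Q$-span of the $h_i$. For $w\in W$, $b\in\Q$ and $\alpha\in H^1(A,\Q)$ we have
$$
(w+be)^g\cdot j_*\alpha=j_*\bigl(\alpha\,(w|_A+b\xi)^g\bigr).
$$
If $b=0$ this vanishes for degree reasons. In general the coefficient of $\xi^g$ on the right is $b^g\alpha$. Hence
$$
W=\{x\in H^2(X_A,\Q)\ |\ x^g\cdot H^3(X_A,\Q)=0\}.
$$
It follows that $\Psi(W)=W'$ and $\Psi(e)\in\pm e'+W'$.

The ring $H^*(\Pi,\Q)$ injects into $H^*(X_A,\Q)$. So the highest nonzero power of $\sum b_ih_i$ has exponent $\sum_{b_i\neq0}(m+i)$. Since $m>r$, this exponent equals $m+i$ only for nonzero multiples of $h_i$. Therefore $\Psi(h_i)=\epsilon_ih_i'$ with $\epsilon_i=\pm1$.

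\medskip\noindent
{\bf Step 2.} For $y\in H^2(A,\Q)$ define an alternating form on $H^1(A,\Q)$ by
$$
b_y(\alpha,\beta)=\int_A\alpha\,\beta\,y^{g-1},
$$
and similarly on $A^\sigma$. Write $y=\sum\lambda_k\,e_k\wedge f_k$ in a suitable basis. Then $b_y$ pairs $e_k$ only with $f_k$, and the value is a fixed nonzero multiple of $\prod_{l\neq k}\lambda_l$. Hence $b_y$ is nondegenerate if and only if $y$ is. In that case $b_y$ is proportional to the form dual to $y$, and so it determines $y$ up to a scalar.

For $w\in W$ we compute
$$
\int_{X_A}j_*\alpha\cdot j_*\beta\cdot w^{g-1}e^{c-2}=(-1)^{c-1}\,b_{w|_A}(\alpha,\beta).
$$
The left side does not change if an element of $W$ is added to $e$, because any product of $g$ elements of $W$ annihilates $H^3$. Put
$$
y_1(w)=(\wedge^2\phi)(w|_A),\qquad y_2(w)=\Psi(w)|_{A^\sigma}.
$$
Both $\Psi$ and $\wedge^{2g}\phi$ preserve the top integral class up to sign. So Step 1 and the displayed formula give $b_{y_2(w)}=\pm b_{y_1(w)}$.

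If $w|_A$ is nondegenerate, we conclude that $y_2(w)=\lambda y_1(w)$ with $\lambda\in\Q$ and $\lambda^{g-1}=\pm1$. Thus $\lambda=\pm1$. Such classes $w$ are Zariski dense in $W$, and $y_1,y_2$ are linear. Hence $y_2=\delta y_1$ on all of $W$ for a single sign $\delta$. In particular
$$
(\wedge^2\phi)(L_i)=\delta\epsilon_iL_i^\sigma .
$$

\medskip\noindent
{\bf Step 3.} The intersection numbers $L_1^{g-1}L_i$ are positive and invariant under conjugation. The map $\wedge^2\phi$ multiplies all of them by the same sign $\det\phi$. So $(\delta\epsilon_1)^{g-1}\delta\epsilon_i=\det\phi$ for all $i$, and $\epsilon=\delta\epsilon_i$ is independent of $i$. The $L_i$ span $\NS(A)\otimes\Q$, which finishes the proof.
\end{proof}

\begin{prp}\label{Detect}
Let $B\neq0$ be a CM abelian variety and $N\geq1$. Put
$$
A_1=\prod_{H\subset B[N]}B/H,\qquad A=A_1\times A_1,
$$
where $H$ runs over all subgroups. If the graded rings $H^*(X_A,\Z)$ and $H^*(X_A^\sigma,\Z)$ are isomorphic, then $\sigma$ or $\iota\sigma$ is compatible with $(B,N)$.
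\end{prp}
\begin{proof}
Apply Lemma \ref{Recover}. If $\epsilon=-1$, we compose with complex conjugation and replace $\sigma$ by $\iota\sigma$. So we may assume that there is an isomorphism
$$
\psi\colon H_1(A,\Z)\to H_1(A^\sigma,\Z)
$$
which carries the Riemann form of each $L\in\NS(A)$ to that of $L^\sigma$.

Fix a polarization on $A_1$. Let $L_0$ be the product polarization on $A$ and $\dagger$ its Rosati involution. The $\dagger$-symmetric elements of $\End(A)\otimes\Q$ are the maps $\lambda_{L_0}^{-1}\lambda_L$ with $L\in\NS(A)\otimes\Q$. So $\psi$ intertwines each of them with its conjugate. The symmetric elements
$$
\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad
\begin{pmatrix}0&a\\a^\dagger&0\end{pmatrix}\quad(a\in\End(A_1)\otimes\Q)
$$
generate the algebra $\End(A)\otimes\Q$. Hence $\psi\circ a=a^\sigma\circ\psi$ for all $a\in\End(A)$.

Next we show that $\psi$ is holomorphic. Let $J$ be the complex structure of $H_1(A,\R)$, and let $J'$ be the one transported from $A^\sigma$ by $\psi$. Both commute with $\End(A)$. Since $A$ is CM, the commutant of $\End(A)$ is commutative, so $J$ and $J'$ commute. If $J\neq J'$, there is thus a vector $x\neq0$ with $J'x=-Jx$. This is impossible, because the Riemann form of $L_0$ is positive for both complex structures.

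So $\psi$ comes from an isomorphism $A\to A^\sigma$ which is compatible with all endomorphisms and all N\'eron-Severi classes. It respects the factors $B/H$ and the quotient maps $B\to B/H$, as these are given by endomorphisms of $A$. Its restriction to a factor $B$ therefore satisfies the three conditions of Definition \ref{Compat}.
\end{proof}

\subsection{Proof of the Main Theorem}
\begin{thm}\label{Main}
Conditions {\rm (a)}, {\rm (b)} and {\rm (c)} of the introduction are equivalent.
\end{thm}
\begin{proof}
Assume (a). The varieties $X^\sigma$ and $X^{\iota\sigma}$ are diffeomorphic, so we may suppose that $\sigma$ fixes $M$. Then (b) follows from Proposition \ref{Approx} and Corollary \ref{ApproxHE}.

Condition (b) implies (c), because the varieties in (c) are of abelian type and have simply connected conjugates.

Assume (c). By Proposition \ref{Detect}, for each pair $(B,N)$ one of $\sigma$ and $\iota\sigma$ is compatible with it. Suppose that $\sigma$ is not compatible with $(B,N)$ and that $\iota\sigma$ is not compatible with $(B',N')$. Then neither is compatible with $(B\times B',NN')$, which is a contradiction. So one of the two automorphisms is compatible with all pairs. It fixes $M$ by Proposition \ref{Criterion}, and this is (a).
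\end{proof}

The varieties $X_A$ used in this proof can be defined over $\bar\Q$. So the theorem remains true if (b) and (c) are restricted to varieties over $\bar\Q$.

\begin{cor}\label{SnFields}
Let $F$ be a number field of degree $n\geq5$ which is not totally real and whose Galois closure has group $S_n$. Let $X$ be a geometrically connected smooth projective variety over $F$ which is of abelian type over $\C$. If $\tau,\tau'\colon F\to\C$ are embeddings for which $X_\tau$ and $X_{\tau'}$ are simply connected, then these two varieties are homotopy equivalent.
\end{cor}
\begin{proof}
Complex conjugation is central in $\Gal(\Qcm/\Q)$, whereas its image in $S_n$ is nontrivial and hence not central. So the image of $\Gal(\bar\Q/\Qcm)$ in $S_n$ is a nontrivial normal subgroup, and contains $A_n$. The group $A_n$ is perfect and $M/\Qcm$ is abelian. Therefore the image of $\Gal(\bar\Q/M)$ also contains $A_n$. It follows that $\tau'=\sigma\tau$ for some $\sigma$ fixing $M$. Being of abelian type is preserved by conjugation, so Theorem \ref{Main} applies to $X_\tau$.
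\end{proof}

The proof also shows that $\Gal(\bar\Q/M)$ is infinite and not solvable.

\subsection{Varieties of Arbitrary Type}
For a general motive there is no Shimura variety to use. We replace it by strong approximation, at the cost of two hypotheses.

\begin{prp}\label{General}
Suppose that $h(X)$ lies in $\langle\Mot\rangle$ for a motive $\Mot$ with the following properties.
\begin{enumerate}
\item[(i)] For every CM abelian variety $B$, all Hodge classes on objects of $\langle\Mot\oplus h^1(B)\rangle$ are absolute Hodge classes.
\item[(ii)] The derived group of the Mumford-Tate group of $\Mot$ is simply connected.
\end{enumerate}
Then every $\sigma$ which fixes $M$ is approximable on $X$.
\end{prp}
\begin{proof}
By (i), the group $G=\Aut^\otimes(\omega)$ of $\Cat=\langle\Mot\rangle$ is the Mumford-Tate group of $\Mot\oplus\Q(1)$. Let $G'$ be its derived group and $T=G/G'$.

\medskip\noindent
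{\bf Step 1.} An object on which $G$ acts through $T$ has a polarizable Hodge structure with commutative Mumford-Tate group. Such Hodge structures lie in the tensor category generated by CM abelian varieties (\cite{DM}, \S6). By (i), the object itself lies in $\langle h^1(B)\rangle$ for a CM abelian variety $B$. Lemma \ref{FieldM} shows that on these objects $\sigma_f$ is an isomorphism of rational Hodge structures, and that it is the identity on $\Q(1)$.

So the image of $\sigma_f$ in $P/G'$ is a rational point. Let $P'\subset P$ be the fibre over this point. It is a $G'$-torsor over $\Q$, and $\sigma_f\in P'(\A_f)$.

\medskip\noindent
{\bf Step 2.} We show that $P'(\R)\neq\emptyset$. Let $\mu$ be the Hodge cocharacter of $G$. Hodge cohomology commutes with base change by $\sigma$. Hence, under any point of $P(\C)$, the Hodge cocharacter of $\omega^\sigma$ corresponds to a conjugate of $\sigma(\mu)$. The conjugacy class of $\mu$ is defined over $\Qcm$, because a conjugate of $\mu$ factors through a $\Q$-torus split by a CM field. As $\sigma$ fixes $\Qcm$, some $\psi\in P(\C)$ respects the Hodge decompositions. The centre of $G$ surjects onto $T$, so we can take $\psi\in P'(\C)$.

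Let $Z$ be the centralizer of the Hodge structure in $G'_\R$. It is a compact group, and $\gamma=\psi^{-1}\bar\psi$ lies in $Z(\C)$. On each pure summand of $\Mot$ choose a bilinear form $Q$ which is a morphism of motives and which polarizes every conjugate (\cite{DM}, \S6). With $C$ the Weil operator, $\langle x,y\rangle=Q(x,C\bar y)$ is a positive definite hermitian form preserved by $Z(\R)$. Let $\langle\ ,\ \rangle_\sigma$ be the corresponding form for the conjugate motive. Since $\psi$ respects $Q$ and $C$, we have
$$
\langle\psi x,\psi y\rangle_\sigma=Q(x,C\gamma\bar y)=\langle x,\gamma^{-1}y\rangle .
$$
So $\gamma$ is self-adjoint and positive. By the polar decomposition of $Z(\C)$ we can write $\gamma=\exp(i\theta)$ with $\theta\in\mathrm{Lie}\,Z(\R)$. Then $\psi\exp(i\theta/2)$ is a real point of $P'$.

\medskip\noindent
{\bf Step 3.} The group $G'$ is simply connected by (ii). By the Hasse principle and Step 2, the torsor $P'$ is trivial over $\Q$. Since $G$ is the Mumford-Tate group of a polarizable Hodge structure, no $\Q$-simple factor of $G'$ is compact over $\R$. By strong approximation $P'(\Q)$ is dense in $P'(\A_f)$. For both theorems see Chapters 6 and 7 of \cite{PR}. We conclude by Lemma \ref{Torsor}.
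\end{proof}

Under the Hodge conjecture, the motivic Galois group of $\bar\Q$ is the inverse limit of the Mumford-Tate groups of motives over $\bar\Q$. Serre asks in \S8 of \cite{Se94} whether its derived group is simply connected; see \cite{Pa} for work on this question.

\begin{cor}\label{Conditional}
Assume the Hodge conjecture, and assume that Serre's question has a positive answer. Then $\sigma\in\Gal(\bar\Q/\Q)$ satisfies {\rm (a)} if and only if $X$ and $X^\sigma$ are homotopy equivalent for every variety $X$ over $\bar\Q$ such that both are simply connected.
\end{cor}
\begin{proof}
The ``if'' part is contained in Theorem \ref{Main}. For the converse we may suppose that $\sigma$ fixes $M$. By assumption the derived motivic Galois group is a product of simply connected almost $\Q$-simple groups. Only finitely many of them act nontrivially on $h(X)$. Let $G_1$ be their product, and divide the motivic Galois group by the remaining factors. The quotient has derived group $G_1$, and it has a finite-dimensional representation which is faithful on $G_1$.

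Let $\Mot$ be the sum of $h(X)$ and the motive given by this representation. It satisfies (ii) of Proposition \ref{General} by construction, and (i) by the Hodge conjecture. Now apply Corollary \ref{ApproxHE}.
\end{proof}

\subsection{Final Comments}
{\bf (A) The fundamental group.} In (b) we assume that both $X$ and $X^\sigma$ are simply connected. If $X$ is simply connected, the comparison theorem only shows that $\pi_1(X^\sigma)$ has no nontrivial finite quotient.

Proposition \ref{Approx}, on the other hand, makes no assumption on $\pi_1$. A rational isomorphism close to $\sigma_f$ preserves the integral lattices. So if $\sigma$ satisfies (a) and $X$ is any variety of abelian type, then the integral cohomology rings of $X$ and $X^\sigma$ modulo torsion are isomorphic. This includes the surfaces of \cite{BCG} whose fundamental groups are changed by $\sigma$.

\medskip\noindent
{\bf (B) Smooth structures.} For small $\mathbb K$, the points of $P(\Q)$ found in Proposition \ref{Approx} are the identity on $\Q(1)$. They therefore send the class of every algebraic cycle to the class of its conjugate. By Proposition \ref{Formal}, for $\sigma$ fixing $M$ the homotopy equivalence in (b) can be chosen to preserve the orientation and the rational Chern classes. We have not shown that it can be chosen to be a diffeomorphism.

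\end{document}
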